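# A counterexample to Berger's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field of characteristic different from 2, we construct a singular integral curve whose module of Kähler differentials is torsion-free. This disproves Berger's conjecture of 1963, and also the Artinian Berger conjecture of Cortiñas, Geller and Weibel. The same method answers Christophersen's problem negatively: there are finite-dimensional local Gorenstein algebras $A$ with $\dim\operatorname{Aut}(A)<0.71\dim A$. The proofs use no computer calculation.

## 1. Introduction

**Berger's conjecture** [1, 2]. *Let $R$ be the local ring of a closed point of a reduced algebraic or algebroid curve over a perfect field. If the universally finite module of differentials $\Omega_R$ is torsion-free, then $R$ is regular.*

### Previous results

The conjecture has been proved in the following cases; see [2, 4] for the original references.

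- Complete intersections (Berger), and more generally deviation at most 3 (Ulrich, Herzog–Waldi).
- Graded singularities (Scheja).
- Smoothable singularities (Bassein).
- Multiplicity at most 9 (Ulrich, Güttes, Isogawa).

In characteristic zero, Cortiñas, Geller and Weibel [4] proved it when the conductor contains the cube of the maximal ideal $\mathfrak m$. They also proposed a stronger statement, the *Artinian Berger conjecture*: if $A$ is a subalgebra of a finite-dimensional principal ideal algebra $B$ and $\Omega_A\to\Omega_B$ is injective, then $A$ is a principal ideal algebra. Huneke, Maitra and Mukundan [7] extended the results of Güttes and of [4]. Further cases are due to Maitra [11], Maitra–Mukundan [12] and Miranda-Neto [13]. To my knowledge, no counterexample was known.

A second question is *Christophersen's problem*. It asks whether every finite-dimensional local algebra $A$ over an algebraically closed field of characteristic zero satisfies
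$$\dim\operatorname{Aut}(A)\ge\dim A-1,$$
with equality only for $k[t]/(t^\ell)$. It was motivated by the question of the existence of rigid curve singularities. Díaz and Liendo [5] recently proved the statement for monomial algebras and list the general case as open.

### New results

**Theorem A.** *Let $k$ be a field of characteristic $\ne2$.*

1. *There is a reduced one-dimensional complete local $k$-algebra $(R,\mathfrak m)$, with residue field $k$ and embedding dimension $2^{14}$, such that $\Omega_R$ is torsion-free. Its conductor contains $\mathfrak m^4$.*
2. *There is a singular integral affine curve $C$ over $k$ such that $\Omega_{C/k}$ is torsion-free.*
3. *If $\operatorname{char}k=0$, then $R/\mathfrak m^4$ is a counterexample to the Artinian Berger conjecture.*

In particular, the exponent 3 in the theorem of Cortiñas, Geller and Weibel is optimal.

**Theorem B.** *Let $k$ be a field of characteristic zero. There is a local Gorenstein $k$-algebra $A$ with residue field $k$ such that*
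$$\dim_kA=417199,\qquad \dim\operatorname{Aut}(A)\le330582.$$
*There are also such algebras of arbitrarily large finite dimension with $\dim\operatorname{Aut}(A)<0.71\dim_kA$.*

The singularity in Theorem A has many branches. We make no claim about the restriction of Berger's conjecture to unibranch singularities, to Gorenstein singularities, or to characteristic 2.

### Method

Our method shares its weight-space viewpoint with that of Díaz and Lucchini Arteche [6, Lemma 3.1]. They split the derivations of a monomial algebra into weight spaces and compute each space from the monomials adjacent to its weight. In that count, a nonconstant monomial contributes one dimension for each variable dividing it. Multiples of the Euler derivation account for only one of these dimensions (compare [5]).

We carry out a weight-by-weight computation for differentials, in the presence of the binomial relations
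$$x_\alpha x_\beta=x_\alpha x_{\alpha+\beta}\qquad(\alpha,\beta\in E),$$
where $E$ is a vector space over $\mathbb F_2$. A weight is now a pair consisting of a degree and a subspace of $E$. Each factorization of a monomial gives a linear relation in its weight space. In degree at least 3 there are so many factorizations that only the Euler dimension survives (Section 2).

The only remaining torsion comes from the forms $x_\alpha dx_\beta-x_\beta dx_\alpha$. We remove all of it by bending the branches of the curve (Sections 3–5). Theorem B is proved in Section 6.

### Conventions

Throughout, $\operatorname{char}k\neq2$. For $R=k[[Y_1,\dots,Y_n]]/I$, the module $\Omega_R$ is the quotient of $\bigoplus R\,dY_i$ by the submodule generated by the $df$ with $f\in I$. If $R$ is the completion of a local ring $\mathcal O$ of a variety, then $\Omega_R=\Omega_{\mathcal O/k}\otimes_{\mathcal O}R$. Angle brackets denote the span over $\mathbb F_2$.

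## 2. The weight spaces

Let $E$ be a finite-dimensional $\mathbb F_2$-vector space. We use the following fact.

$(\ast)$ *For $j\ge2$, two $j$-tuples in $E$ with the same span are related by a sequence of permutations and moves*
$$(\alpha_1,\alpha_2,\alpha_3,\dots)\mapsto(\alpha_1,\alpha_1+\alpha_2,\alpha_3,\dots).$$

Indeed, two surjections from $\mathbb F_2^j$ onto the same space differ by an element of $\mathrm{GL}_j(\mathbb F_2)$, and this group is generated by elementary matrices.

**Proposition 1.** *Let $(R,\mathfrak m)$ be a quotient of $k[[Y_\alpha:\alpha\in E]]$, and let $y_\alpha$ be the image of $Y_\alpha$. Suppose that*
$$y_\alpha y_\beta-y_\alpha y_{\alpha+\beta}\in\mathfrak m^3\qquad\text{for all }\alpha,\beta\in E.\tag{1}$$
*Then for each $j\ge3$, the class of $y_{\alpha_1}\cdots y_{\alpha_{j-1}}\,dy_{\alpha_j}$ in $\mathfrak m^{j-1}\Omega_R/\mathfrak m^j\Omega_R$ depends only on $U=\langle\alpha_1,\dots,\alpha_j\rangle$.*

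We denote this class by $\omega_{j,U}$.

*Proof.* By (1) and $(\ast)$, the class of $y_{\alpha_1}\cdots y_{\alpha_i}$ modulo $\mathfrak m^{i+1}$ depends only on $i$ and $\langle\alpha_1,\dots,\alpha_i\rangle$.

First let $j=3$. Fix a linear surjection $\pi:\mathbb F_2^3\to U$ and put $z_a=y_{\pi(a)}$. Every triple spanning $U$ is the image under $\pi$ of a basis of $\mathbb F_2^3$.

For a plane $L\subset\mathbb F_2^3$ and a vector $c\notin L$, let $\phi(L,c)$ be the class of $z_az_b\,dz_c$ modulo $\mathfrak m^3\Omega_R$, where $a,b$ is a basis of $L$. By the first paragraph, this does not depend on the choice of $a,b$. We must show that $\phi$ is constant.

Since $d(\mathfrak m^4)\subset\mathfrak m^3\Omega_R$, the class $\sigma$ of $d(z_az_bz_c)$ is the same for all bases $a,b,c$ of $\mathbb F_2^3$. The Leibniz rule gives
$$\phi(\langle a,b\rangle,c)+\phi(\langle b,c\rangle,a)+\phi(\langle a,c\rangle,b)=\sigma.\tag{2}$$

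Write (2) with third basis vector $c$, $c+a$, $c+b$, $c+a+b$ in turn, and add the four equations with signs $+,-,-,+$. The second terms cancel in pairs, as do the third terms and the right-hand sides. With $L=\langle a,b\rangle$, we obtain
$$\phi(L,c)-\phi(L,c+a)-\phi(L,c+b)+\phi(L,c+a+b)=0.$$
Add to this the same identity with $b$ replaced by $a+b$. The result is
$$2\phi(L,c)=2\phi(L,c+a).$$
Here $a$ is any nonzero vector of $L$, and the complement of $L$ is $c+L$. Hence $\phi(L,c)=\phi(L)$ is independent of $c$.

Now take distinct planes $L=\langle a,b\rangle$ and $L'=\langle a,b'\rangle$, and put $c=b+b'$. Both $a,b,c$ and $a,b',c$ are bases, and $\langle b,c\rangle=\langle b',c\rangle$. Comparing (2) for these two bases gives $\phi(L)=\phi(L')$. This proves the case $j=3$.

Let $j>3$. The class in question is symmetric in the first $j-1$ indices. By the case $j=3$, it is also symmetric in the last three. So it is symmetric in all indices. By (1) it is invariant under $\alpha_2\mapsto\alpha_1+\alpha_2$. Now apply $(\ast)$. ∎

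## 3. A packing of subspaces

**Lemma 2.** *Let $E=\mathbb F_2^{14}$. One can assign to each two-element subset $\{\alpha,\beta\}\subset E$ a four-dimensional subspace $P_{\alpha\beta}=P_{\beta\alpha}$ containing it, so that subspaces assigned to different subsets intersect in dimension at most 2.*

We use Weil's bound for Kloosterman sums ([3], [9, Theorem 5.45]). It says that for a nontrivial additive character $\psi$ of $\mathbb F_q$ and $s,s'\in\mathbb F_q$ not both zero,
$$\Big|\sum_{z\ne0}\psi(sz+s'/z)\Big|\le2\sqrt q.$$

*Proof.* Identify $E$ with $\mathbb F_q$, where $q=2^{14}$. For an $\mathbb F_2$-subspace $U$, the subspace polynomial
$$f_U(T)=\prod_{u\in U}(T-u)$$
is additive, so it involves only the monomials $T^{2^i}$. Call a four-dimensional subspace $P$ *admissible* if the coefficient of $T^8$ in $f_P$ is zero.

If $P\ne P'$ are admissible, then $f_P-f_{P'}$ is a nonzero polynomial of degree at most 4 that vanishes on $P\cap P'$. Thus $\dim(P\cap P')\le2$.

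We claim that every two-dimensional subspace $W$ lies in at least 120 admissible subspaces. Write $f_W=T^4+aT^2+bT$. Let $V=f_W(\mathbb F_q)$, an additive subgroup of index 4. The four-dimensional subspaces $P\supset W$ correspond bijectively to the two-dimensional subspaces $Q=f_W(P)$ of $V$, and $f_P=f_Q\circ f_W$. If $u,v$ is a basis of $Q$, then
$$f_Q=T^4+(u^2+uv+v^2)T^2+uv(u+v)T.$$
So $P$ is admissible exactly when
$$u^2+uv+v^2=c,\qquad\text{where }c=a^4.\tag{3}$$

Let $\zeta\in\mathbb F_q$ be a primitive cube root of unity. The linear bijection
$$(u,v)\mapsto(z,z')=(u+\zeta v,\;u+\zeta^2v)$$
turns (3) into $zz'=c$. It maps $V\times V$ onto a subgroup $\Gamma\subset\mathbb F_q^2$ of index 16. By orthogonality of characters,
$$\#\{z\ne0:(z,c/z)\in\Gamma\}=\frac1{16}\sum_{\chi\in\Gamma^\perp}\ \sum_{z\neq0}\chi(z,c/z).$$
The inner sum equals $q-1$ for the trivial character. Each of the other 15 inner sums either equals $q-1$ or satisfies Weil's bound. The count is therefore at least
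$$\frac{q-1-30\sqrt q}{16}=\frac{12543}{16}>783.$$

So (3) has at least 784 nonzero solutions in $V\times V$. At most three of them are $\mathbb F_2$-dependent, namely $(w,0)$, $(0,w)$ and $(w,w)$ with $w^2=c$. Each $Q$ has six ordered bases, and $781/6>120$. This proves the claim.

Every two-element subset of $E$ therefore lies in at least 120 admissible subspaces. Every admissible subspace contains exactly $\binom{16}2=120$ two-element subsets. Hall's marriage theorem now gives an injective assignment of admissible subspaces to two-element subsets, each subspace containing its subset. ∎

## 4. The curve

### 4.1. Möbius algebras

Let $E$ be a finite-dimensional $\mathbb F_2$-space. Let $X$ be a set of subspaces of $E$ that is closed under passing to subspaces and contains all subspaces of dimension at most 3. Let $\Lambda=k^X$ be the algebra of functions $X\to k$.

For any subspace $U\subset E$, define $e_U\in\Lambda$ by
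$$e_U(Q)=\begin{cases}1&\text{if }U\subset Q,\\0&\text{otherwise.}\end{cases}$$
Then $e_Ue_{U'}=e_{U+U'}$, and $e_U=0$ for $U\notin X$. The $e_U$ with $U\in X$ form a basis of $\Lambda$, because their matrix of values is unitriangular.

For $\alpha\in E$ write $e_\alpha=e_{\langle\alpha\rangle}$; in particular $e_0=1$. Put
$$F_j=\operatorname{span}_k\{e_U:\dim U\le j\}.$$
The $e_\alpha$ form a basis of $F_1$, and $F_j$ is spanned by the products $e_{\alpha_1}\cdots e_{\alpha_j}$.

### 4.2. The perturbation

Until the end of Section 5, let $E=\mathbb F_2^{14}$, and fix a total order on $E$. Call the subspaces $P_{\alpha\beta}$ of Lemma 2 *blocks*. Let $X$ consist of the blocks and all subspaces of dimension at most 3.

Then $F_j=\Lambda$ for $j\ge4$, and the elements $e_{P_{\alpha\beta}}$ with $\alpha<\beta$ give a basis of $\Lambda/F_3$.

**Lemma 3.** *There are elements $\varepsilon_\beta\in\Lambda$, for $\beta\in E$, such that modulo the vector subspace $F_3$,*
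$$e_\alpha\varepsilon_\beta\equiv\begin{cases}\phantom{-}e_{P_{\alpha\beta}}&\text{if }\alpha<\beta,\\ \phantom{-}0&\text{if }\alpha=\beta,\\ -e_{P_{\alpha\beta}}&\text{if }\alpha>\beta.\end{cases}\tag{4}$$

*Proof.* Fix a block $P$. For a linear form $\lambda:P\to\mathbb F_2$, put $h_\lambda=e_P$ if $\lambda=0$, and $h_\lambda=e_P-2e_{\ker\lambda}$ otherwise. We compute $e_\gamma h_\lambda$ for $\gamma\in E$.

Suppose $\gamma\notin P$. Then $P+\langle\gamma\rangle$ has dimension 5, so it is not in $X$. For $\lambda\ne0$, the four-dimensional space $\ker\lambda+\langle\gamma\rangle$ meets $P$ in dimension 3, so it is not a block. Hence $e_\gamma h_\lambda=0$ for all $\lambda$.

Suppose $\gamma\in P$. Then $e_\gamma e_P=e_P$. For $\lambda\neq0$, the product $e_\gamma e_{\ker\lambda}$ equals $e_{\ker\lambda}\in F_3$ if $\lambda(\gamma)=0$, and equals $e_P$ otherwise. Hence, for all $\lambda$,
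$$e_\gamma h_\lambda\equiv(-1)^{\lambda(\gamma)}e_P\pmod{F_3}.$$

For $\alpha\in P$, put $g_{P,\alpha}=\frac1{16}\sum_\lambda(-1)^{\lambda(\alpha)}h_\lambda$. Orthogonality of characters gives
$$e_\gamma\,g_{P,\alpha}\equiv\delta_{\gamma,\alpha}\,e_P\pmod{F_3}\qquad\text{for all }\gamma\in E.$$
Therefore
$$\varepsilon_\beta=\sum_{\alpha<\beta}g_{P_{\alpha\beta},\alpha}-\sum_{\alpha>\beta}g_{P_{\alpha\beta},\alpha}$$
satisfies (4). ∎

### 4.3. The ring

Put
$$y_\alpha=e_\alpha t+\varepsilon_\alpha t^2\in\Lambda[[t]]\qquad(\alpha\in E).$$
Define $R$ to be the image of the homomorphism
$$k[[Y_\alpha:\alpha\in E]]\longrightarrow\Lambda[[t]],\qquad Y_\alpha\longmapsto y_\alpha,$$
and let $\mathfrak m$ be its maximal ideal. For $j\ge2$, put
$$N_j=\prod_{i\ge j}F_it^i.$$
Note that $N_j=t^j\Lambda[[t]]$ for $j\ge4$.

**Lemma 4.** *For $j\ge2$ we have $\mathfrak m^j=N_j$ and*
$$y_{\alpha_1}\cdots y_{\alpha_j}\in e_{\langle\alpha_1,\dots,\alpha_j\rangle}t^j+N_{j+1}.\tag{5}$$
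*The ring $R$ satisfies (1). It is reduced, has dimension one and embedding dimension $2^{14}$, and has normalization $\Lambda[[t]]$. Its conductor contains $\mathfrak m^4$.*

*Proof.* For $j\ge3$, (5) holds because $N_{j+1}=t^{j+1}\Lambda[[t]]$. For $j=2$, we have
$$y_\alpha y_\beta=e_\alpha e_\beta t^2+(e_\alpha\varepsilon_\beta+e_\beta\varepsilon_\alpha)t^3+\varepsilon_\alpha\varepsilon_\beta t^4,$$
and the coefficient of $t^3$ lies in $F_3$ by (4).

By (5), for each $i\ge2$ the monomials of degree $i$ in the $y_\alpha$ lie in $N_i$ and span $N_i/N_{i+1}$. By successive approximation, the image of $(Y_\alpha:\alpha\in E)^j$ is exactly $N_j$. Thus $\mathfrak m^j=N_j$. Condition (1) follows from (5), since $\langle\alpha,\beta\rangle=\langle\alpha,\alpha+\beta\rangle$.

The $e_\alpha$ are linearly independent, so the $y_\alpha$ give a basis of $\mathfrak m/\mathfrak m^2$. Finally, $\Lambda[[t]]$ is a finite product of copies of $k[[t]]$, and $R\supset\mathfrak m^4=t^4\Lambda[[t]]$. So $\Lambda[[t]]$ is finite over $R$ and has the same total ring of fractions. The remaining assertions follow. ∎

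## 5. Proof of Theorem A

### Part (1)

Write $\Omega=\Omega_R$. The derivation $t\,\frac{d}{dt}:R\to\Lambda[[t]]$ induces an $R$-linear map
$$\rho:\Omega\to\Lambda[[t]],\qquad\rho(dy_\alpha)=e_\alpha t+2\varepsilon_\alpha t^2.$$
The target is a torsion-free $R$-module. By Lemma 4, it remains only to prove that $\rho$ is injective.

Proposition 1 applies to $R$. So for $j\ge3$, the space $\mathfrak m^{j-1}\Omega/\mathfrak m^j\Omega$ is spanned over $k$ by the classes $\omega_{j,U}$ with $\dim U\le j$.

**Step 1: $\omega_{j,U}=0$ if $U\notin X$.**

First let $j=4$. Then $U$ has a basis $\alpha_1,\dots,\alpha_4$. Since $e_U=0$, (5) shows that $y_{\alpha_1}\cdots y_{\alpha_4}\in\mathfrak m^5$. The differential of this product therefore lies in $\mathfrak m^4\Omega$. By the Leibniz rule and Proposition 1, its class is $4\omega_{4,U}$. Hence $\omega_{4,U}=0$.

In general, $U$ contains a four-dimensional subspace $U'\notin X$. This is clear if $\dim U=4$. If $\dim U\ge5$, take two four-dimensional subspaces of $U$ meeting in dimension 3; at most one of them is a block. Choose a $j$-tuple spanning $U$ whose last four entries form a basis of $U'$. This exhibits $\omega_{j,U}$ as a multiple of $\omega_{4,U'}=0$.

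**Step 2: $\rho$ is injective on $\mathfrak m^2\Omega$.**

For $j\ge3$ we have
$$\rho(y_{\alpha_1}\cdots y_{\alpha_{j-1}}dy_{\alpha_j})\in e_{\langle\alpha_1,\dots,\alpha_j\rangle}t^j+N_{j+1}.$$
Hence $\rho(\mathfrak m^{j-1}\Omega)\subset N_j$, and $\rho$ induces a map
$$\mathfrak m^{j-1}\Omega/\mathfrak m^j\Omega\longrightarrow N_j/N_{j+1}\cong F_j,\qquad\omega_{j,U}\longmapsto e_U.$$
By Step 1, the source is spanned by the $\omega_{j,U}$ with $U\in X$ and $\dim U\le j$. Their images are linearly independent, so this map is injective.

It follows that $\ker\rho\cap\mathfrak m^2\Omega$ is contained in $\bigcap_j\mathfrak m^j\Omega$. This intersection is zero by Krull's theorem.

**Step 3: $\rho$ is injective.**

Put $\theta_{\alpha\beta}=y_\alpha dy_\beta-y_\beta dy_\alpha$. Expanding gives
$$\rho(\theta_{\alpha\beta})=(e_\alpha\varepsilon_\beta-e_\beta\varepsilon_\alpha)t^3.$$
We have
$$2y_\alpha dy_\beta=d(y_\alpha y_\beta)+\theta_{\alpha\beta},\qquad \mathfrak m^2=F_2t^2+\mathfrak m^3,\qquad d(\mathfrak m^3)\subset\mathfrak m^2\Omega.$$
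So every $\omega\in\Omega$ can be written as
$$\omega=\sum_\alpha a_\alpha\,dy_\alpha+d(bt^2)+\sum_{\alpha<\beta}c_{\alpha\beta}\theta_{\alpha\beta}+\eta,\tag{6}$$
with $a_\alpha,c_{\alpha\beta}\in k$, $b\in F_2$ and $\eta\in\mathfrak m^2\Omega$. Then
$$\rho(\omega)=\sum_\alpha a_\alpha(e_\alpha t+2\varepsilon_\alpha t^2)+2bt^2+\sum_{\alpha<\beta}c_{\alpha\beta}(e_\alpha\varepsilon_\beta-e_\beta\varepsilon_\alpha)t^3+\rho(\eta),$$
where $\rho(\eta)\in N_3$.

Suppose $\rho(\omega)=0$. The coefficient of $t$ gives $a_\alpha=0$ for all $\alpha$. The coefficient of $t^2$ then gives $b=0$. By (4), the coefficient of $t^3$ gives
$$2\sum_{\alpha<\beta}c_{\alpha\beta}\,e_{P_{\alpha\beta}}\equiv0\pmod{F_3},$$
so all $c_{\alpha\beta}$ vanish. Hence $\omega=\eta\in\mathfrak m^2\Omega$, and $\omega=0$ by Step 2. This proves part (1).

### Part (2)

Choose a smooth integral affine curve $\operatorname{Spec}D$ over $k$ with $|X|$ distinct rational points. If $k$ is infinite, take the affine line. Over a finite field, use the standard fact that there are smooth curves with arbitrarily many rational points.

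Let $\mathfrak r\subset D$ be the ideal of the chosen points. Local parameters identify the $\mathfrak r$-adic completion of $D$ with $\Lambda[[t]]$. Put
$$\mathcal O=D\cap R,\qquad\mathfrak p=\mathcal O\cap\mathfrak r,\qquad C=\operatorname{Spec}\mathcal O.$$

Since $\mathfrak r^4\subset\mathcal O$, the ring $D$ is finite over $\mathcal O$. By the Artin–Tate lemma, $\mathcal O$ is a finitely generated $k$-algebra. So $C$ is an integral affine curve, and it is smooth away from $\mathfrak p$.

We have $\mathfrak r^4\subset\mathfrak p\subset\mathfrak r$, and $\mathcal O/\mathfrak r^j=R/t^j\Lambda[[t]]$ for $j\ge4$. Hence the completion of $\mathcal O_{\mathfrak p}$ is $R$, and $C$ is singular at $\mathfrak p$.

By faithful flatness, $\Omega_{\mathcal O_{\mathfrak p}/k}$ embeds in $\Omega_R$, and nonzero elements of $\mathcal O_{\mathfrak p}$ are nonzerodivisors in $R$. By part (1), $\Omega_{C/k}$ is torsion-free.

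### Part (3)

Let $\operatorname{char}k=0$. Then $A=R/\mathfrak m^4$ is a subalgebra of the principal ideal algebra $B=\Lambda[t]/(t^4)$, and
$$\Omega_B=\big(\Lambda[t]/(t^3)\big)\,dt.$$

Lift an element of $\ker(\Omega_A\to\Omega_B)$ to $\omega\in\Omega_R$. Then $\rho(\omega)\in t^4\Lambda[[t]]$. Termwise integration gives $f\in t^4\Lambda[[t]]=\mathfrak m^4$ with $\rho(df)=\rho(\omega)$. Since $\rho$ is injective, $\omega=df$, and this maps to zero in $\Omega_A$.

So $\Omega_A\to\Omega_B$ is injective. But the maximal ideal of $A$ needs $2^{14}$ generators, so $A$ is not a principal ideal algebra. ∎

## 6. Proof of Theorem B

Let $\operatorname{char}k=0$. Take $E=\mathbb F_2^s$ with $s=2m\ge8$, and put $n=2^s$. Apply Section 4.1 with $X$ the set of all subspaces of $E$. Let $h_j$ be the number of $j$-dimensional subspaces, and put $\ell=\sum_jh_j=\dim_k\Lambda$.

Define
$$S=\prod_{j\ge0}F_jt^j\subset\Lambda[[t]],\qquad x_\alpha=e_\alpha t,\qquad w=\sum_{\alpha\ne0}x_\alpha.$$
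The ring $S$ is complete and local. Its maximal ideal $\mathfrak n$ is generated by the $x_\alpha$, which include $x_0=t$, and $\mathfrak n^j=\prod_{i\ge j}F_it^i$. Our algebra is
$$A=S/uS,\qquad u=t+w^2.$$

**Step 1: $A$ is Gorenstein of dimension $\ell$ over $k$.**

The ring $H=S/tS=\bigoplus_jF_j/F_{j-1}$ is the graded Möbius algebra of the lattice of subspaces. It has a basis of classes $[U]$ of degree $\dim U$. The product $[U][U']$ equals $[U+U']$ if $U\cap U'=0$, and is zero otherwise. The algebra $H$ is known to be Gorenstein [10]; we include a short proof.

Let $\tau:\Lambda\to k$ extract the coefficient of the basis element $e_E$. By Möbius inversion, the value of $\tau$ on the indicator function of a point $Q\in X$ is
$$\mu(Q,E)=(-1)^c\,2^{c(c-1)/2}\ne0,\qquad c=\operatorname{codim}Q.$$
So the form $(a,b)\mapsto\tau(ab)$ on $\Lambda$ is nondegenerate. The spaces $F_{j-1}$ and $F_{s-j}$ are orthogonal. They have complementary dimensions, because $h_i=h_{s-i}$. Hence $F_{s-j}^\perp=F_{j-1}$, and the multiplication pairing $H_j\times H_{s-j}\to H_s\cong k$ is perfect. Thus $H$ is Gorenstein.

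Since $t$ is a nonzerodivisor, $S$ is Gorenstein. In $\Lambda[[t]]$, the element $u$ is $t$ times a unit. So $u$ is a nonzerodivisor and $A$ is Gorenstein. As $S$ has finite codimension in $\Lambda[[t]]$,
$$\dim_kA=\dim_k\Lambda[[t]]/(u)=\ell.$$

Duality over the Artinian Gorenstein ring $A$ now gives
$$\dim\operatorname{Aut}(A)=\dim_k\operatorname{Der}(A)=\dim_k\operatorname{Hom}_A(\Omega_A,A)=\dim_k\Omega_A.$$

**Step 2: $\dim_k\Omega_A\le\binom n2+\dim_kH/w^2H$.**

The derivation $t\,\frac d{dt}$ induces a surjection $\rho:\Omega_S\to\mathfrak n$ with $\rho(dx_\alpha)=x_\alpha$.

Proposition 1 applies to $S$. For each $j\geq 3$, the classes $\omega_{j,U}$ map to the linearly independent elements $e_Ut^j$. As in Step 2 of Section 5, $\rho$ is therefore injective on $\mathfrak n^2\Omega_S$.

Write an element of $\ker\rho$ in the form (6), with $x_\alpha$ in place of $y_\alpha$. Now $\rho(\theta_{\alpha\beta})=0$, so we obtain successively $a_\alpha=0$, $b=0$ and $\eta=0$. Thus $\ker\rho$ is spanned over $k$ by the $\binom n2$ forms $\theta_{\alpha\beta}$ with $\alpha<\beta$.

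Put $u'=\rho(du)=t+2w^2$. Since $\Omega_A=\Omega_S/(u\Omega_S+S\,du)$, we get
$$\dim_k\Omega_A\le\binom n2+\dim_k\frac{\mathfrak n}{u\mathfrak n+u'S}.$$
The ideal $u\mathfrak n+u'S$ has codimension at most one in $(u,u')=(t,w^2)$, and $\mathfrak n$ has codimension one in $S$. So the last term is at most $\dim_kS/(t,w^2)=\dim_kH/w^2H$.

**Step 3: the count.**

For $\dim U=j$, we have $w[U]=2^j\sum[U']$, summed over the $(j+1)$-dimensional spaces $U'\supset U$. Hence the matrix of $w^2:H_j\to H_{j+2}$ is $3\cdot2^{2j+1}$ times the inclusion matrix of $j$-spaces in $(j+2)$-spaces.

Kantor's theorem [8] says that the inclusion matrix between the subspaces of two given dimensions in a finite vector space has maximal rank in characteristic zero. The sequence $(h_j)$ is symmetric and unimodal. With $h_j=0$ for $j<0$, it follows that
$$\dim_kH/w^2H=\sum_j\max(0,h_j-h_{j-2})=h_m+h_{m-1}.$$
We conclude that
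$$\dim\operatorname{Aut}(A)\le\binom{2^{2m}}2+h_m+h_{m-1}.\tag{7}$$

For $s=8$,
$$(h_0,\dots,h_4)=(1,\ 255,\ 10795,\ 97155,\ 200787).$$
So $\ell=417199$, and (7) gives
$$\dim\operatorname{Aut}(A)\le32640+200787+97155=330582.$$

As $m\to\infty$,
$$\frac{h_{m-1}}{h_m}=\frac{2^m-1}{2^{m+1}-1}\to\frac12,\qquad\frac{h_{m-2}}{h_{m-1}}=\frac{2^{m-1}-1}{2^{m+2}-1}\to\frac18.$$
The binomial coefficient in (7) is $o(h_m)$, because $h_m\ge2^{m^2}$. Also $\ell\ge h_m+2h_{m-1}+2h_{m-2}$. Therefore
$$\limsup_{m\to\infty}\frac{\dim\operatorname{Aut}(A)}{\dim_kA}\le\frac{3/2}{17/8}=\frac{12}{17}<0.71.\qquad∎$$
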